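\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The scaling law for the Yang-Mills heat flow]{The global scaling law for the Yang-Mills heat flow, with and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time dynamics of the Yang-Mills heat flow on $\R^4$ in terms of the tail of the initial data. In the $SO(4)$-equivariant class we prove a scaling law for all smooth data that approach a vacuum at infinity, and we determine exactly when its remainder is bounded. We then remove the symmetry. For any compact connected structure group and any charge, a finite energy solution whose self-dual energy tends to zero follows a path of instantons. This path solves an ordinary differential equation driven, up to integrable errors, by the free heat evolution of the initial self-dual curvature. For one $SU(2)$ instanton the equation is a linear system in $\R^4$. It shows that a tail which makes every equivariant solution blow up can make a non-equivariant one blow down.
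\end{abstract}
\maketitle

\section{Introduction}

{\bf The Yang-Mills heat flow.} Let $G\subset SU(n)$ be a closed connected subgroup, with Lie algebra $\g$ normed by $|X|^2=-\operatorname{tr}X^2$. A connection on $\R^4$ is a $\g$-valued $1$-form $A$. Its curvature $F_A=dA+A\wedge A$ splits into self-dual and anti-self-dual parts $F^\pm$, and gauge transformations act by $g\cdot A=gAg^{-1}-dg\,g^{-1}$. We study the behavior as $t\to\infty$ of
\begin{equation}\label{YM}
\partial_tA=-D_A^*F_A,\qquad A(0)=A_0 .
\end{equation}
The flow decreases the energy $\|F\|_{L^2}^2$ and preserves the charge $(\|F^-\|_{L^2}^2-\|F^+\|_{L^2}^2)/8\pi^2$.

{\bf Instantons.} An instanton is a smooth finite energy connection with $F^+=0$. By a \emph{framed instanton} we mean a $1$-form $B\in L^2(\R^4)$ of the form $g\cdot B'$, with $B'$ an instanton and $g\in H^1_{loc}(\R^4;G)$. We then put $F_B=gF_{B'}g^{-1}$.

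Identify $\R^4$ with the quaternions $\HH$, let $(e_1,e_2,e_3)=(i,j,k)$, and define a basis $\omega_1,\omega_2,\omega_3$ of $\Lambda^+$ by $dx\wedge d\bar x=-2\sum e_a\omega_a$. For $G=SU(2)$, every instanton of charge one is gauge equivalent \cite{AHS,U2} to a BPST instanton \cite{BPST}, which in framed form reads
$$
B_{z,q}=\frac{q\,\operatorname{Im}(y\,d\bar y)\,\bar q}{|y|^2(|q|^2+|y|^2)},\qquad y=x-z,\quad q\in\HH\setminus\{0\}.
$$
Its center is $z$, its scale is $|q|$, and $q/|q|$ is its frame at infinity.

{\bf The $SO(4)$-equivariant case.} For $A=\frac{\psi(r,t)}{2r^2}\operatorname{Im}(\bar x\,dx)$, $r=|x|$, the flow becomes
\begin{equation}\label{psi}
\psi_t=\psi_{rr}+\frac1r\psi_r-\frac{2}{r^2}\psi(\psi-1)(\psi-2),
\end{equation}
with instantons $Q_\la=2r^2/(r^2+\la^2)$. The function $u=\psi/r^2$ solves a radial heat equation on $\R^6$:
\begin{equation}\label{u}
u_t=u_{rr}+\frac5ru_r+(6-2r^2u)u^2 .
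\end{equation}

{\bf Long time behavior.} After the work of Struwe \cite{St} and of Schlatter, Struwe and Tahvildar-Zadeh \cite{SST}, Waldron \cite{W2} excluded finite time singularities in dimension four. Infinite time bubbling on $\R^4$ was constructed in \cite{SWZ}. Tribe \cite{Tr} excluded it for equivariant connections on the trivial bundle over $S^4$.

Our starting point is the paper of Sire, Wei, Zheng and Zhou \cite{SWZZ}. Given a tail $|\Theta_0|\sim r^{-2}(\log r)^{-\alpha}$ with $0<\alpha<1$, they construct by gluing a solution of \eqref{u} whose scale satisfies, to leading order, $\log\la(t)\approx-\frac32\int^{\sqrt t}r\Theta_0\,dr$. The scale may therefore tend to $0$, tend to $\infty$, or oscillate. A law of this type was first found by Gustafson, Nakanishi and Tsai \cite{GNT} for the $2$-equivariant harmonic map heat flow near one bubble. Jeong and Kim \cite{JK}, following Kim and Merle \cite{KM}, extended it to all finite energy solutions of that equation. These laws all concern scalar radial equations.

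Without symmetry, the closest result is that of Dayaprema and Waldron \cite[Theorem 1.1]{DW}. They prove that a finite energy classical solution with $\|F_{A_0}^+\|_{L^2}^2<8\pi^2$ satisfies
\begin{equation}\label{hyp}
\|F^+(t)\|_{L^2}\to0\quad\text{as }t\to\infty,
\end{equation}
and that it converges to an instanton if moreover $F^+_{A_0}\in L^p$ for some $1<p<2$. This leaves open the dynamics in the energy class, where convergence can fail.

{\bf Results: the scaling law for all data, and its form without symmetry.} Our first theorem needs no smallness, no decay rate and no finiteness of the energy.

\begin{theorem}\label{T1}
Let $\Theta_0$ be a smooth radial function on $\R^6$ with $r^2\Theta_0\to0$ as $r\to\infty$. Let $\Theta$ be its free heat evolution in $\R^6$, and put
$$N(t)=\int_0^t\!\!\int_0^\infty\Theta(r,\tau)^2\,r\,dr\,d\tau .$$
The solution of \eqref{u} with $u(r,0)=\frac2{1+r^2}+\Theta_0(r)$ is global. There is $\la(t)>0$ such that $\sup_r|r^2u(r,t)-Q_{\la(t)}(r)|\to0$ and
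\begin{equation}\label{law}
\log\la(t)=-\frac32\int_1^{\sqrt t}r\Theta_0(r)\,dr+\mathcal R(t).
\end{equation}
If $N(\infty)<\infty$, then $\mathcal R(t)$ has a finite limit. Otherwise $\mathcal R(t)=(9+o(1))N(t)$.
\end{theorem}

\begin{remark}\label{R1}
(1) The theorem covers all smooth data with $\psi_0(\infty)=2$. If $\psi_0(\infty)=0$, the proof shows that $\psi\to0$ uniformly. Finite energy data are of one of these two types, so they never produce bubble towers. Also $N(\infty)\le\frac14\int_0^\infty r^3\Theta_0^2\,dr$, so $\mathcal R$ converges when the energy is finite. This case is the analogue of the one-bubble law of \cite{JK}.

(2) If $\Theta_0=\pm r^{-2}(\log r)^{-\alpha}$ for large $r$, then $\mathcal R$ converges for $\alpha>\frac12$, while
\begin{equation}\label{second}
\mathcal R(t)=\Big(3\log2-\frac34+o(1)\Big)\int_2^{\sqrt t}\frac{dr}{r(\log r)^{2\alpha}}\qquad\text{for }0<\alpha\le\frac12 .
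\end{equation}
This confirms the leading term in \cite[Theorem 1.1]{SWZZ}. It also shows that the bounded remainder stated there does not hold for these data when $\alpha\le\frac12$.
\end{remark}

We now drop the symmetry. For a $1$-form $B\in L^2(\R^4)$ and a constant $M\in\Lambda^+\otimes\g$, let $\cH_BM$ be the solution $\xi$ of $\nabla_B^*\nabla_B\xi=0$ with $\xi-M\in L^4$ and $\nabla_B\xi\in L^2$. Define
$$V(B,M)=-2D_B^*\cH_BM .$$
We will see that this vector field is globally Lipschitz on $L^2$. We call a smooth gauge on $\{r\ge1\}$ \emph{balanced} for $A_0$ if in this gauge
$$
\int_{r\ge1}\frac{|A_0|^2}{r^2}\,dx<\infty,\qquad\int_1^\infty\big|\overline{A_0(\partial_r)}\big|\,dr<\infty,
$$
where the bar denotes the mean over the sphere of radius $r$. Let $\Gamma_t$ be the heat kernel of $\R^4$.

\begin{theorem}\label{T2}
Let $A$ be a smooth solution of \eqref{YM} on $\R^4\times[0,\infty)$ with bounded energy, satisfying \eqref{hyp}. Then $A_0$ has a balanced gauge. Fix any such gauge, and in it define
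$$m(t)=\int_{r\ge1}\Gamma_t(x)\,F_{A_0}^+(x)\,dx\in\Lambda^+\otimes\g .$$
There are a time-independent $g\in H^1_{loc}(\R^4;G)$ and a path $B\in C^1([t_1,\infty);L^2)$ of framed instantons such that
\begin{equation}\label{close}
\|g\cdot A(t)-B(t)\|_{L^2(r\le t^{1/8})}\le t^{-\frac1{16}+o(1)},\qquad\|gF_{A(t)}g^{-1}-F_{B(t)}\|_{L^2(\R^4)}\to0,
\end{equation}
and
\begin{equation}\label{ODE}
\dot B=V(B,M(t)),\qquad M(t)=\gamma(t)m(t)\gamma(t)^{-1}+E(t),
\end{equation}
where $\gamma(t)\in G$ and $\int_{t_1}^\infty(|\dot\gamma|+|E|)\,dt<\infty$.
\end{theorem}

\begin{corollary}\label{C}
In Theorem \ref{T2}, write $m=\sum m_a\omega_a$.
\begin{enumerate}
\item If $m\in L^1(1,\infty)$, then $A(t)$ converges in $L^2_{loc}$, and $F_{A(t)}$ in $L^2$, to an $H^1_{loc}$ gauge transform of an instanton.
\item Let $G=SU(2)$ and let the charge be one. Then $B(t)$ is gauge equivalent to $B_{z,q(t)}$, where $z$ is constant and
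\begin{equation}\label{linear}
\dot q=2\sum_{a=1}^3m_a(t)\,q\,e_a+\mathcal E(t)q,\qquad\mathcal E\in L^1([t_1,\infty);\operatorname{End}_\R\HH).
\end{equation}
The scale $\la=|q|$ satisfies $\log\la(t)=o(\sqrt{\log t})$.
\item In case (2), suppose that outside a ball $A_0$ is the equivariant connection with $\psi_0=2+(\log r)^{-\alpha}$, $\frac12<\alpha<1$. Then
$$\log\la(t)=\frac{\sigma}{1-\alpha}(\log\sqrt t)^{1-\alpha}+C+o(1),\qquad\sigma\in\Big\{-\frac32,\ \frac12\Big\},$$
and both values of $\sigma$ occur.
\end{enumerate}
\end{corollary}

\begin{remark}
Hypothesis \eqref{hyp} is necessary for \eqref{close}. By \cite{DW} it holds whenever $\|F_{A_0}^+\|^2_{L^2}<8\pi^2$. We say nothing about non-equivariant solutions that violate it, and we do not compute the integrable terms in \eqref{ODE}. The condition in (1) involves only the spherical mean of $F^+_{A_0}$. It holds under the $L^p$ assumption of \cite{DW}, where a stronger mode of convergence is obtained.
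\end{remark}

The proof of Theorem \ref{T1} rests on a gradient bound in the spirit of Modica \cite{Mo} and on the identity \eqref{cubic}. For Theorem \ref{T2} we treat $F^+$ as a force acting on the instanton, and the Lipschitz bound for $V$ takes the place of modulation theory. The use of the closed inequality for $|F^+|$ follows \cite{W1,DW}. The use of improved Kato inequalities on a neck goes back to R\aa de \cite{Ra}. Our gauge is a version of the caloric gauge of Oh and Tataru \cite{OT}. We were also guided by the dipole coupling of an instanton to a weak field \cite{CDG}, and by the hyperk\"ahler geometry of framed instantons \cite{Ma}, in which $V$ is formally the gradient of a moment map.

Section \ref{S2} contains the linear estimates, and Section \ref{S3} proves Theorem \ref{T1}. In Section \ref{S4} we prove decay estimates and fix the gauge. Section \ref{S5} identifies $M(t)$, and Section \ref{S6} constructs $B(t)$. Corollary \ref{C} is proved in Section \ref{S7}.

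\section{Estimates for the linear problems}\label{S2}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$ and $S_\rho=\{\rho\le r\le2\rho\}$. We put $\chi_\rho=\chi(r/\rho)$, where $\chi$ is a cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Universal bilinear expressions are denoted by $X*Y$, and $\Delta_B=-\nabla_B^*\nabla_B$. Integrations by parts are justified by inserting $\chi_\rho$ and letting $\rho\to\infty$. By Kato's inequality, $\|\zeta\|_4+\|\zeta/r\|_2\lesssim\|\nabla_B\zeta\|_2$ for $\zeta\in L^4$. We use the Weitzenb\"ock formulas
$$
2D^\pm D^*=\nabla^*\nabla+F^\pm*\quad\text{on }\Omega^\pm,
$$
and the fact that on $1$-forms both $DD^*+D^*D$ and $DD^*+2D^*D^+$ have the form $\nabla^*\nabla+F*$. We also use Uhlenbeck's theorem \cite{U1}: a connection on the unit ball with sufficiently small $\|F\|_{L^2}$ has a Coulomb gauge in which $\|B\|_{W^{1,p}}\lesssim\|F\|_{L^p}$ for $p=2,3$.

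\begin{lemma}\label{Lip}
For $B\in L^2$, the section $\cH_BM$ exists, is unique and linear in $M$, and satisfies $|\cH_BM|\le|M|$. Moreover $V(0,M)=0$ and
$$\|V(B',M)-V(B,M)\|_2\le C|M|\,\|B'-B\|_2 .$$
\end{lemma}

\begin{proof}
The space $H_B=\{\zeta\in L^4:\nabla_B\zeta\in L^2\}$ is a Hilbert space for $\|\nabla_B\zeta\|_2$, and $\nabla_BM=[B,M]\in L^2$. So $\xi=\cH_BM$ is the unique minimizer of $\|\nabla_B\xi\|_2$ on $M+H_B$. Replacing $\xi$ by $\min(1,|M|/|\xi|)\xi$ does not increase this norm, hence $|\xi|\le|M|$.

Let $v=B'-B$ and $\zeta=\cH_{B'}M-\xi$. Since $\xi$ and $\zeta$ are bounded, $\zeta\in H_B\cap H_{B'}$. Testing both equations with $\zeta$ gives
$$\|\nabla_{B'}\zeta\|_2^2=-\langle[v,\xi],\nabla_{B'}\zeta\rangle-\langle\nabla_B\xi,[v,\zeta]\rangle .$$
Testing the equation for $\xi$ with $|\zeta|^2\xi$ gives
$$\big\||\zeta|\nabla_B\xi\big\|_2\le2|M|\,\big\|d|\zeta|\big\|_2\le2|M|\,\|\nabla_{B'}\zeta\|_2 .$$
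Therefore $\|\nabla_{B'}\zeta\|_2\lesssim|M|\|v\|_2$, and the claim follows.
\end{proof}

\begin{lemma}\label{Ell}
Let $B$ be smooth, with $\|F\|_2\le K$ and $F\in L^4$. Let $\xi$ be a smooth bounded section with $\nabla\xi,\Delta_B\xi\in L^2$, and put $n=\|\xi\|_\infty+\|\Delta_B\xi\|_2$. Then, with constants depending on $K$,
$$
\|\nabla^2\xi\|_2+\|\nabla\xi\|_4\lesssim n,\qquad\|\nabla^2\xi\|_4\lesssim\|\Delta_B\xi\|_4+n\|F\|_4,\qquad\|\nabla\xi\|_8^2\lesssim\|\xi\|_\infty\|\nabla^2\xi\|_4 .
$$
\end{lemma}

\begin{proof}
Let $\omega=D\xi$, so that $D\omega=[F,\xi]$ and $D^*\omega=-\Delta_B\xi$. Integration by parts in $\int|\omega|^{2p-2}\langle\omega,D\xi\rangle$ gives $\|\omega\|_{2p}^2\lesssim\|\xi\|_\infty\|\nabla\omega\|_p$ for $p=2,4$. The Weitzenb\"ock formula gives $\|\nabla\omega\|_2^2\lesssim n^2+K\|\omega\|_4^2$. This proves the first and third estimates.

For the second, rescale so that $\|F\|_4$ is a small fixed constant (if $F=0$ the estimate is classical). On every unit ball there is a gauge with $\|B\|_{L^{12}}\lesssim1$. The interior estimate for $d+d^*$ then bounds the $L^4$ norm of $\nabla\omega$ on the half ball by the $L^4$ norms of $D\omega$, $D^*\omega$ and $\omega$ on the ball. Sum the fourth powers over a covering and scale back.
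\end{proof}

\begin{lemma}\label{Wt}
Let $\omega\in L^2$ be smooth and supported in $\{r\ge r_0\}$. Suppose that either
\begin{itemize}
\item $\omega$ is a $1$-form, $\cD\omega=(D^*\omega,\sqrt2D^+\omega)$ and $\ell=\frac32$, or
\item $\omega$ is an anti-self-dual $2$-form, $\cD\omega=\sqrt2D^*\omega$ and $\ell=\frac52$.
\end{itemize}
Put $w=\min\{(r/\rho)^\ell,(r/\rho)^{-1/2}\}$. There is $\eta_0>0$ such that $\|F\|_{L^2(r\ge r_0)}\le\eta_0$ implies
$$\|w\omega/r\|_2\lesssim\|w\cD\omega\|_2 .$$
\end{lemma}

\begin{proof}
Let $f=|\omega|$ and $\nu=rw'/w\in\{\ell,-\frac12\}$. Modulo $\cD\omega$, each component of $\nabla_r\omega$ is a signed sum of three tangential derivatives in the first case, and of two in the second, and no tangential derivative is used twice. Hence $\sqrt c\,|f_r|\le|\nabla\omega|+C|\cD\omega|$, with $c=\frac43$ and $c=\frac32$ respectively.

Pair the Weitzenb\"ock formula with $w^2\omega$, and add the identity $0=2\int\partial_r(w^2r^2f^2)r^{-3}dx$. This gives
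$$
\int w^2\Big(|\nabla\omega|^2+2(\nu+2)f_r\frac fr+4(\nu+1)\frac{f^2}{r^2}\Big)\lesssim\int w^2\Big(|\cD\omega|^2+|\cD\omega|\frac fr+|F|f^2\Big).
$$
In all four cases $(\nu+2)^2<4c(\nu+1)$. So the left side controls $\int w^2(|\nabla\omega|^2+f^2/r^2)$, up to a multiple of $\|w\cD\omega\|_2^2$. The curvature term is at most $\eta_0\|wf\|_4^2$, and is absorbed by Sobolev's inequality.
\end{proof}

\begin{lemma}\label{Cmp}
(a) Let $B$ and $B'=B+v$ be smooth, with $v,F,F'\in L^2\cap L^4$. Then they have the same charge, and
$$\|F'-F\|_2^2\lesssim\|F'^+-F^+\|_2^2+(\|F\|_4+\|F'\|_4)\|v\|_2\|v\|_4 .$$
(b) Let $B_n$ be smooth. If $B_n\to B$ in $L^2_{loc}$ and $F_{B_n}\to\Phi$ in $L^2$ with $\Phi^+=0$, then $B$ is an $H^1_{loc}$ gauge transform of an instanton, and $F_B=\Phi$.
\end{lemma}

\begin{proof}
(a) The charge densities differ by the differential of an $L^1$ form. Next, $F'-F=D_Cv$ with $C=B+v/2$, and $F_C=\frac12(F+F')-\frac14v\wedge v$. Also $\int\langle D_Cv\wedge D_Cv\rangle=\int\langle v\wedge[F_C\wedge v]\rangle$, where the quartic term vanishes by the Jacobi identity. Now use $|X|^2=2|X^+|^2-*\langle X\wedge X\rangle$ and H\"older's inequality.

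(b) The curvatures do not concentrate. So on small balls there are Coulomb gauges $g_n$ with $g_n\cdot B_n$ small in $H^1$, and then $g_n$ is bounded in $H^1$. A weak limit $g$ puts $B$ in a small $H^1$ Coulomb gauge with curvature $g\Phi g^{-1}$. Thus $g\cdot B$ is anti-self-dual and smooth. Transition functions between smooth connections are smooth, and every bundle over $\R^4$ is trivial.
\end{proof}

\section{Global scaling law: Proof of Theorem \ref{T1}}\label{S3}

In this section $s=\log r$, $y=r/\sqrt t$ and $f(\psi)=2\psi(\psi-1)(\psi-2)$, so that $r^2\psi_t=\psi_{ss}-f(\psi)$. By comparison with constants, $\psi$ is bounded and $u$ is bounded below.

As in \cite{SST}, global existence follows from a barrier. With $Q=Q_\mu$ and $z=Kr^2$, the function $\bar\psi=Q(1+z)$ satisfies
$$\bar\psi_{ss}-f(\bar\psi)=2zQ(2-Q)(3+2Q)+6(1-Q)Q^2z^2-2Q^3z^3\le14z(1+z)Q(2-Q).$$
So $\bar\psi$ is a supersolution for $\mu=\mu_0e^{-14Kt}$. The function $\bar\psi/r^2$ is bounded on finite time intervals, and it dominates $u$ at $t=0$ if $K$ and $1/\mu_0$ are large.

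Interior estimates give $|\psi_s|+|\psi_{ss}|\lesssim1$ for $y\le2$, and $|\psi_s|\lesssim y$ for $y\ge1$.

\smallskip\noindent{\bf Step 1: a gradient bound.} Put $p=\psi_s-\psi(2-\psi)$ and $\phi=p/r^2$. A direct computation gives
\begin{equation}\label{phi}
\psi_t=\phi_s+2(2-\psi)\phi,\qquad\phi_t=\phi_{rr}+\frac3r\phi_r-\frac{2(2-\psi)^2}{r^2}\phi-2\phi^2,
\end{equation}
and the first equation implies
\begin{equation}\label{cubic}
\partial_t(\psi^3/3)=(\psi^2\phi)_s-2\psi p^2r^{-2}.
\end{equation}
For $t>0$, $\phi$ is a smooth radial function on $\R^4$ which vanishes at $0$ and at infinity. The maximum principle gives $\phi\le1/(2t)$. The function $2-\psi$ also solves \eqref{psi}. Its $\phi$ is again smooth, and the potential $2\psi^2/r^2$ is now regular, so the same bound holds. Therefore $|\psi_s|\le\psi(2-\psi)+y^2/2$. In particular,
\begin{equation}\label{Mod}
\psi\ge-y^2/4,\qquad|p|\le4\psi_++y^2 .
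\end{equation}

\smallskip\noindent{\bf Step 2: the parabolic region.} For each $\delta>0$, we claim that $\psi(r,t)\to2$ as $r\to\infty$, uniformly for $0\le t\le r^2/\delta^2$.

Given $r_n\to\infty$, a subsequence of $\psi(r_nr,r_n^2t)$ converges locally uniformly on $\{r>0,\,t\ge0\}$ to a bounded solution $\Psi$ with initial value $2$. Since $f$ is increasing on $(-\infty,\frac13]$, the function $v=(Q_\mu-\Psi)_+$ satisfies $v_t\le v_{rr}+v_r/r+C_\mu v$. It is bounded and vanishes initially, and a point has zero capacity in $\R^2$. Thus $v=0$ for every $\mu$, and $\Psi\ge2$. The same argument for $(\Psi-2)_+$ gives $\Psi=2$, which proves the claim.

By interior estimates, $p\to0$ uniformly on $\delta\le y\le2$. Likewise $|\psi_s|\le o(1)\sqrt{T/t}$ for $\sqrt T\le r\le2\sqrt T$ and $t\le T$, as $T\to\infty$.

\smallskip\noindent{\bf Step 3: only one bubble survives.} Let $I(t)=\frac13\int\chi(y)\psi^3ds$. By \eqref{cubic} and \eqref{Mod},
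$$I\ge-C,\qquad\dot I\le\frac Ct-2\int_{y\le1}\psi_+p^2r^{-2}ds .$$
So the last integral is at most $C/t$ along a sequence $t_n\to\infty$.

Consider such a time, and a point with $y\le1$ where $\mu:=|p|\ge4y^2$. On an interval of length $c\mu$ to its left we have $|p|\ge\mu/2$, and hence $\psi\ge\mu/16$ by \eqref{Mod}. Thus $\mu^4\lesssim y^2$. It follows that $|p|\lesssim y^{1/2}$ on $y\le1$ at $t=t_n$.

By \eqref{phi}, $|p|$ is a subsolution of $r^2v_t=v_{ss}-2v_s+2|p|v$, and it is $O(r^4)$ at the origin. For $v=y^\beta t^{-\kappa}$ we have
$$r^2v_t-v_{ss}+2v_s=\big(\beta(2-\beta)-(\beta/2+\kappa)y^2\big)v .$$
Fix $\eta\le\frac1{10}$. For large $n$, Step 2 and the bound at $t_n$ give $|p|\le\eta y^{1/4}$ on the parabolic boundary of $\{y\le\frac12,\ t\ge t_n\}$. The function $\eta y^{1/4}$ is a supersolution there as long as $|p|\le\frac15$, so the inequality holds in the whole region. Then $(\eta+C_\eta/t)y^{3/2}$ is a supersolution too. Since $\eta$ is arbitrary,
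\begin{equation}\label{p}
|p|\le o(1)\,y^{3/2}\qquad\text{for }y\le2,\ t\to\infty .
\end{equation}

\smallskip\noindent{\bf Step 4: the profile.} For large $t$, \eqref{p} and Step 2 show that $\psi=1$ at exactly one radius $\la(t)$, and that $\la=o(\sqrt t)$. The difference $v=\psi-Q_\la$ vanishes at $r=\la$ and solves $v_s=(2-2Q_\la-v)v+p$. When this equation is integrated away from $r=\la$, in either direction, the kernel of its linear part is $O(e^{-2|s-s'|})$. A continuity argument gives $v=o(1)$, and Gronwall's inequality then gives
\begin{equation}\label{prof}
|\psi-Q_\la|\le o(1)\,y^{3/2}\qquad\text{for }y\le2 .
\end{equation}
Together with Step 2, this proves uniform convergence. It also gives
$$I(t)=\tfrac83\log(\sqrt t/\la)+C+o(1).$$
On the other hand, \eqref{cubic} and \eqref{p} give $\dot I=(\frac43+o(1))/t$. Hence $\log\la=o(\log t)$.

If instead $\psi_0(\infty)=0$, apply Step 2 to $2-\psi$. Step 3 is unchanged, and integrating $\psi_s=\psi(2-\psi)+p$ inward from $y=1$ gives $\psi\to0$ uniformly.

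\smallskip\noindent{\bf Step 5: the law.} The function $\theta=\psi-2$ satisfies
\begin{equation}\label{theta}
\theta_t=\big(r^{-2}(\theta_s+2\theta)\big)_s-r^{-2}(6\theta^2+2\theta^3).
\end{equation}
Let $\rho=(1+t)^{1/4}$. For large $T$ and $0\le t\le T$, set
$$J(t)=\int\Big[\chi_\rho\frac{\psi^3}3+(\chi_{\sqrt T}-\chi_\rho)\Big(\frac83+4\theta\Big)\Big]ds .$$
We differentiate $J$ using \eqref{cubic} and \eqref{theta}.

For $\rho\le r\le2\rho$ we have $|\theta|+|\theta_s|\lesssim t^{-3/8}$, by \eqref{p} and \eqref{prof}. There the two densities differ by $O(t^{-3/4})$, and the two fluxes differ by $O(t^{-5/4})$. Also $\int\chi_\rho p^2r^{-2}ds\lesssim t^{-5/4}$. These terms are integrable in $t$ and do not depend on $T$. By Step 2, the flux through $r\sim\sqrt T$ has time integral $o(1)$. At the endpoints,
$$J(T)=I(T)+o(1),\qquad J(0)=\frac83\log\sqrt T+4\int_1^{\sqrt T}r\Theta_0\,dr+C+o(1).$$
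Therefore \eqref{law} holds with
\begin{equation}\label{Rem}
\mathcal R(T)=\int_0^T\!\!\int(1-\chi_\rho)(9\theta^2+3\theta^3)r^{-2}\,ds\,dt+C+o(1).
\end{equation}

Let $\|h\|_T^2=\int_0^T\!\int h^2r^{-2}ds\,dt$, so that $N(T)=\|r^2\Theta\|_T^2$, and let $\tilde\theta=(1-\chi_\rho)\theta$. As $t\to\infty$, $\theta\to0$ uniformly on $r\ge\rho$. Hence $r^2\tilde\theta_t=\tilde\theta_{ss}-4\tilde\theta+h$ with $\|h\|_T\le o(1)\|\tilde\theta\|_T+C$. The difference $v=\tilde\theta-r^2\Theta$ solves the same equation, has initial value in $L^2(ds)$, and satisfies
\begin{equation}\label{en}
\frac12\frac d{dt}\int v^2ds+\int(v_s^2+2v^2)r^{-2}ds=\int hv\,r^{-2}ds .
\end{equation}
So $\|\tilde\theta\|_T=(1+o(1))N(T)^{1/2}+O(1)$. Inserting this in \eqref{Rem} proves the theorem. \qed

\begin{proof}[Proof of Remark \ref{R1}]
The bound for $N(\infty)$ is \eqref{en} with $v=r^2\Theta$ and $h=0$. In $\R^6$,
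$$e^{t\Delta}r^{-2}=\frac1{4t}\int_0^1(1-\tau)e^{-\tau r^2/4t}\,d\tau,\qquad\int_0^\infty(e^{t\Delta}r^{-2})^2r\,dr=\frac{4\log2-1}{24\,t}.$$
For the tails in (2), rescaling and dominated convergence show that $\dot N(t)$ is asymptotic to the last quantity times $(\log\sqrt t)^{-2\alpha}$. This gives \eqref{second}.
\end{proof}

\section{Decay estimates and the choice of gauge}\label{S4}

From now on $A$ is as in Theorem \ref{T2}, and $P=F^+=\sum P_a\omega_a$. Constants may depend on $A$. The time $t_1$ is large and will be increased finitely many times. The flow gives
\begin{equation}\label{eqs}
\dot A=-2D^*P=-2D^*F^-,\qquad D^*\dot A=0,\qquad\dot P=D^+\dot A=\Delta_AP+P*P .
\end{equation}
By Kato's inequality, $v=|P|$ and $v=|F|$ satisfy $(\partial_t-\Delta)v\le Cv^2$, and $(\partial_t-\Delta)|\dot A|\le C|F||\dot A|$.

We use $\eps$-regularity in the following form (see \cite[Section 3]{DW}). Suppose that such a $v$ has $L^2$ norm at most $\eta\le\eta_0$ on the ball of radius $\rho$ about $x$, at all times in $[t-\rho^2,t]$. Then $\rho^2v(x,t)\lesssim\eta$.

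The energy identity gives $\dot A\in L^2(\R^4\times\R_+)$, and its local form is
\begin{equation}\label{loc}
\frac d{dt}\int(1-\chi_\rho)|F|^2\le C\int|d\chi_\rho||F||\dot A|\le C\min\{\rho^{-1}\|\dot A\|_2,\ \|\dot A\|_4\}.
\end{equation}
Since $\int_0^t\|\dot A\|_2=o(\sqrt t)$, it follows that
\begin{equation}\label{ext}
\|F(t)\|_{L^2(r\ge\sqrt t)}\to0 .
\end{equation}
It also follows that on each bounded time interval the energy is uniformly small outside a large ball. So $F(t)\in L^\infty$, locally uniformly in $t>0$.

Define
$$
\eps(t)^2=t^{-1/10}+\int_0^\infty\min\Big\{\frac\tau t,\frac t\tau\Big\}^{1/10}\|\dot A(\tau)\|_2^2\,d\tau,\qquad\tilde\eps(t)=\eps(t)+t^{3/2}\|\dot P(t)\|_4 .
$$
Then $\eps\to0$, $\int_1^\infty\eps^2dt/t<\infty$, and $\eps(\tau)\le\max\{\tau/t,t/\tau\}^{1/20}\eps(t)$. We let $L(t)$ denote any function of the form $C\exp(C\int_1^t\eps\,d\tau/\tau)$. Thus $\log L(t)=o(\sqrt{\log t})$, and in particular $L(t)=t^{o(1)}$.

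\begin{lemma}\label{Dec}
For $t\ge t_1$,
\begin{gather*}
\sqrt t\,\|\nabla P\|_2+t\big(\|P\|_\infty+\|\dot P\|_2+\|\nabla P\|_4\big)\lesssim\eps(t),\\
\int_t^{2t}\tilde\eps^2\,\frac{d\tau}\tau\lesssim\eps(t)^2,\qquad\|F(t)\|_4\le L(t).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{hyp}, the Weitzenb\"ock formula and Sobolev's inequality, $\|P\|_4\lesssim\|\nabla P\|_2\lesssim\|\dot A\|_2$ for large $t$. By $\eps$-regularity, $|P|\lesssim1/t$. The mean value inequality then gives
$$\|P(t)\|_\infty\lesssim t^{-3/2}\int_{t/2}^t\|P\|_4\,d\tau\lesssim\eps/t .$$
Differentiating \eqref{eqs} and using $D^*\dot A=0$, we find
$$\ddot A=-2D^*\dot P+\dot A*P,\qquad\ddot P=\Delta_A\dot P+2\nabla_\mu[\dot A_\mu,P]+P*\dot P .$$
Hence
$$
\frac d{dt}\|\dot A\|_2^2+\|\dot P\|_2^2\le\frac Ct\|\dot A\|_2^2,\qquad\frac d{dt}\|\dot P\|_2^2+\|\nabla\dot P\|_2^2\le\frac Ct\|\dot P\|_2^2+\frac C{t^2}\|\dot A\|_2^2 .
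$$
Integrating these in turn against cutoffs in time gives the bounds for $\|\nabla P\|_2$, $\|\dot P\|_2$ and $\tilde\eps$. Consequently
\begin{equation}\label{DP}
\big\||\dot P|+|P|^2\big\|_2\lesssim\eps/t,\qquad\big\||\dot P|+|P|^2\big\|_4\lesssim\tilde\eps\,t^{-3/2},
\end{equation}
and the same bounds hold for $\Delta_AP$. Lemma \ref{Ell} now gives $\|\nabla P\|_4\lesssim\eps/t$ and
$$\|\partial_tF\|_4\lesssim\|\nabla^2P\|_4\lesssim\tilde\eps\,t^{-3/2}+(\eps/t)\|F\|_4 .$$
Gronwall's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{Neck}
For $t\ge t_1$ we have $\|F(t)\|_{L^2(r\ge L(t))}\le\eta_0$. For $\rho\ge2L(t)$,
\begin{align}
\|F\|_{L^2(S_\rho)}&\lesssim(L/\rho)^{3/2}+\eps\rho/\sqrt t,\label{nF}\\
\rho^{-1}\|\nabla P\|_{L^2(S_\rho)}&\lesssim\frac{\tilde\eps}t\Big[(L/\rho)^{3/2}+(\rho/\sqrt t)^{1/2}\Big].\label{nP}
\end{align}
\end{lemma}

\begin{proof}
We first prove both estimates with $L$ replaced by any $r_0$ such that $\|F(t)\|_{L^2(r\ge r_0)}\le\eta_0$.

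Apply Lemma \ref{Wt} to $(1-\chi_{r_0})F^-$. Since $w\le1$, we get
$$\rho^{-1}\|F^-\|_{L^2(S_\rho)}\lesssim r_0^{-1}(r_0/\rho)^{5/2}+\|\dot A\|_2 .$$
Together with $\|P\|_{L^2(S_\rho)}\lesssim\rho\|P\|_4$, this is \eqref{nF}.

For $\rho\ge\sqrt t$, \eqref{nP} follows from the bound for $\|\nabla P\|_4$. For $\rho\le\sqrt t$, apply Lemma \ref{Wt} to $(1-\chi_{r_0})DP_a$. The cutoff contributes $(r_0/\rho)^{3/2}\|\nabla P\|_4$, and $|\cD DP_a|\lesssim|\dot P|+|P|^2$. We estimate the latter by \eqref{DP}, using $\|w\|_{L^4(r\le\sqrt t)}\lesssim\rho^{1/2}t^{1/4}$ and $w\le(\rho/\sqrt t)^{1/2}$ for $r\ge\sqrt t$. This gives \eqref{nP}.

It remains to control $r_0$. Suppose that $\|F(\tau)\|_{L^2(r\ge r_0)}\le\eta_0/2$; at $\tau=t_1$ this holds for some $r_0$. By \eqref{loc} and $\|\dot A\|_4\lesssim\eps/t$, we have $\|F(t)\|_{L^2(r\ge2r_0)}\le\eta_0$ until $\int_\tau^t\eps\,dt'/t'$ reaches a fixed $c>0$. At that time, summing \eqref{nF} over dyadic $\rho\le\sqrt t$ and using \eqref{ext} gives
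$$\|F(t)\|_{L^2(r\ge Kr_0)}\le CK^{-3/2}+o(1)\le\eta_0/2$$
for a fixed large $K$, provided $t_1$ is large. Iterating gives $r_0\le L(t)$.
\end{proof}

For $t'\ge t\ge2t_1$ and $8L(t')\le r\le4\sqrt t$, we obtain the pointwise bounds
\begin{equation}\label{pt}
r^2|F(t)|\le t^{o(1)}r^{-3/2}+\frac{Cr}{\sqrt t},\qquad r|A(t')-A(t)|\le(t')^{o(1)}r^{-3/2}+C\eps(t)\Big(\frac r{\sqrt t}\Big)^{1/2}.
\end{equation}
The first follows from \eqref{nF} and $\eps$-regularity. For the second, apply the mean value inequality to $|\dot A|$ on cylinders of radius $r/8$, insert \eqref{nP}, and integrate in time.

\begin{proposition}\label{Gauge}
There is a time-independent gauge transformation $g$, smooth on $\R^4\setminus\{0\}$ and homogeneous of degree zero near $0$, after which
\begin{equation}\label{A1}
r|A(x,t)|\le t^{o(1)}r^{-3/2}+C\eps(t)(r/\sqrt t)^{1/2}\qquad\text{for }t\ge t_1,\ t^{1/16}\le r\le4\sqrt t .
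\end{equation}
Moreover, the numbers $\alpha_\rho=\sup_{t\le\rho^2}\rho^{-1}\|A(t)\|_{L^2(S_\rho)}$ are square summable over dyadic $\rho\ge1$.
\end{proposition}

\begin{proof}
Let $\{\beta_j\}$ be a dyadic partition of unity, with $\beta_j$ supported where $r\sim2^j$. For large $r$ put $A_\infty=\sum\beta_jA(2^{8j})$. By \eqref{pt}, $|F_{A_\infty}|\le r^{-7/2+o(1)}$.

In a radial gauge, the restrictions of $A_\infty$ to the spheres, viewed on $S^3$, therefore converge uniformly at the rate $r^{-3/2+o(1)}$. Their curvatures tend to zero and $S^3$ is simply connected. So the limit has trivial holonomy, and a $C^1$ gauge transformation of $S^3$ removes it. Approximate this transformation in $C^1$ by a smooth one depending on $r$, with error decaying exponentially. We obtain a smooth gauge in which $|A_\infty|\le r^{-5/2+o(1)}$. We extend it inward, homogeneously near $0$.

Now \eqref{A1} follows from \eqref{pt}, applied between the times $t$ and $2^{8j}\sim r^8$. Finally,
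$$\alpha_\rho\lesssim\sup_{S_\rho}r|A(\cdot,\rho^2)|+\|\dot A\|_{L^2(S_\rho\times\R_+)},$$
and both terms are square summable.
\end{proof}

We work in this gauge from now on, and note that $g\in H^1_{loc}$. We call a connection \emph{regular} if it is smooth once $g$ is undone. Lemmas \ref{Ell} and \ref{Cmp} apply to regular connections.

\section{The outer problem}\label{S5}

Fix a smooth $\varphi\ge0$ supported in $S_1$ with $\int\varphi=1$, and set
$$R=R(t)=t^{1/8},\qquad\varphi_R=R^{-4}\varphi(\cdot/R),\qquad M(t)=\int\varphi_RP(t)\,dx .$$
Then $M$ is continuous and $|M|\lesssim\eps/t$.

\begin{proposition}\label{Outer}
The gauge of Proposition \ref{Gauge} is balanced. For every balanced gauge, $M$ has the form stated in \eqref{ODE}.
\end{proposition}

\begin{proof}
{\bf Step 1: a quadratic integral.} Let $r_1(\tau)=(1+\tau)^{1/16}$ and $Z=|\nabla P|+|P|/r$. We claim that
\begin{equation}\label{J}
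\int_0^\infty\!\!\int_{r\ge r_1(\tau)}\Big(Z^2+\frac{|A|Z}{r^2}\Big)dx\,d\tau<\infty .
\end{equation}
For $\tau\ge t_1$ we have $\|Z\|_2\lesssim\|\dot A\|_2$, by Hardy's inequality. For $\tau\le t_1$ the Weitzenb\"ock formula gives $\|Z\|_{2}\lesssim1+\|\dot A\|_2$, because $P$ is small in $L^2$ outside a fixed ball and bounded inside it. This handles the first term.

For the second, decompose into dyadic annuli $S_\rho$. The part with $\tau\le\rho^2$ is at most $C\sum\alpha_\rho\|Z\|_{L^2(S_\rho\times\R_+)}<\infty$. For $\tau\ge\max\{\rho^2,t_1\}$, Lemma \ref{Dec} gives $\|Z\|_{L^2(S_\rho)}\lesssim\rho\eps/\tau$. By \eqref{A1}, the sum over these $\rho$ is at most $C(\eps/\tau)(\tau^{-3/32+o(1)}+\eps)$, which is integrable. The remaining region is compact.

\smallskip\noindent{\bf Step 2: Duhamel's formula.} Let $\beta=1-\chi_{r_1}$. By \eqref{eqs}, $Y=\beta P$ solves $(\partial_t-\Delta)Y=Y^0+\partial_\mu Y^1_\mu$, where
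\begin{align*}
Y^0&=\beta([A_\mu,\nabla_\mu P]+P*P)+(\dot\beta+\Delta\beta)P-\partial_\mu\beta\,[A_\mu,P],\\
Y^1_\mu&=\beta[A_\mu,P]-2P\,\partial_\mu\beta .
\end{align*}
For $t\ge t_1$ we have $M(t)=\int\varphi_RY(t)$. For $l=0,1$, the convolution of $\varphi_R$ with the heat kernel satisfies
$$|\partial^l(\varphi_{R(t)}*\Gamma_{t-\tau})|\lesssim(r^2+t-\tau+R(\tau)^2)^{-2-l/2}.$$
Its integral over $t\ge\tau$ is therefore $O((r+R(\tau))^{-2-l})$. So the source terms contribute to $M$ a function whose $L^1(dt)$ norm is at most
$$C\iint\frac{|Y^0|}{(r+R(\tau))^2}+\frac{|Y^1|}{(r+R(\tau))^3}\,dx\,d\tau .$$
The terms containing derivatives of $\beta$ give $O(\tau^{-1}r_1^2/R^2)=O(\tau^{-9/8})$ at large times $\tau$. The other terms are controlled by \eqref{J}. Finally, $\|\varphi_R*\Gamma_t-\Gamma_t\|_2\lesssim Rt^{-3/2}$ is integrable. Hence
\begin{equation}\label{Mcal}
M(t)-\int_{r\ge1}\Gamma_tP(0)\,dx\in L^1(t_1,\infty).
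\end{equation}

\smallskip\noindent{\bf Step 3: the gauge is balanced.} The first condition follows from $\sum\alpha_\rho^2<\infty$. By Stokes' theorem, $d^*P$ has zero flux through spheres, so $|\overline{\dot A(\partial_r)}|\lesssim\overline{|A||P|}$. Integrating over $0\le\tau\le r^8$ and using \eqref{A1}, we get
$$\big|\overline{A_0(\partial_r)}\big|\le r^{-5/2+o(1)}+C\int_0^{r^8}\overline{|A||P|}\,d\tau .$$
This is integrable in $r$ by \eqref{J}.

\smallskip\noindent{\bf Step 4: change of gauge.} Let $A_0=h\cdot A_0'$ with $A_0'$ balanced, so that $dh=hA_0'-A_0h$. Poincar\'e's inequality on spheres gives
$$\int_{r\ge1}\frac{|h-\bar h|^2}{r^4}\,dx<\infty,\qquad|\bar h'|\lesssim\big|\overline{A_0(\partial_r)}\big|+\big|\overline{A'_0(\partial_r)}\big|+r\,\overline{|A_0|^2+|A_0'|^2}.$$
Thus the matrix $\bar h(r)$ has bounded variation, and its limit lies in $G$. Let $k(r)\in G$ be the nearest point to $\bar h(r)$ for large $r$, extended as a constant for the remaining $r$. Then $k'\in L^1(dr)$ and $|h-k|/r^2\in L^2(r\ge1)$. Moreover
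$$\int_0^\infty\Gamma_t(x)\,|h(x)-k(\sqrt t)|\,dt\lesssim\frac{|h(x)-k(r)|+b(r)}{r^2},\qquad b(r)=\int_0^\infty\min\Big\{\frac r\rho,\frac\rho r\Big\}^2|k'(\rho)|\,d\rho .$$
Since $b\in L^1\cap L^\infty(dr/r)$, the right side belongs to $L^2(r\ge1)$. Pair it with $|P(0)|\in L^2$ and use \eqref{Mcal}. This gives the form of $M$ in \eqref{ODE}, with $\gamma(t)=k(\sqrt t)$.
\end{proof}

\section{Solving the inner problem: Proof of Theorem \ref{T2}}\label{S6}

Let $\tilde A=\chi_RA$. This is a regular connection in $L^2$. We write $e(t)$ for any function bounded by $(1+\tilde\eps(t))t^{-17/16+o(1)}$. By \eqref{A1} and \eqref{nP},
\begin{equation}\label{ann}
\sup_{S_R}|A|\le R^{-5/2+o(1)},\qquad t^{-1}\|A\|_{L^2(S_R)}+\|\nabla P\|_{L^2(S_R)}\le e(t).
\end{equation}
We have $F_{\tilde A}=\chi_RF+d\chi_R\wedge A+(\chi_R^2-\chi_R)A\wedge A$. So \eqref{ext} and Lemmas \ref{Dec} and \ref{Neck} give
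\begin{equation}\label{tA}
\|F_{\tilde A}^+\|_2\le t^{-3/16+o(1)},\quad\|F_{\tilde A}\|_4\le t^{o(1)},\quad\|F_{\tilde A}-F_A\|_2\to0,\quad\|\partial_t\tilde A\|_4\lesssim t^{-1}.
\end{equation}

\smallskip\noindent{\bf Step 1: $\tilde A$ is an approximate solution.} Let $\tilde P=\chi_RP+(1-\chi_R)M$. By \eqref{ann} and Poincar\'e's inequality, $\|P-M\|_{L^2(S_R)}\le Re(t)$. Hence
$$\|\nabla_{\tilde A}\tilde P-\chi_R\nabla_AP\|_2\le e(t),\qquad\|\partial_t\tilde A+2D_{\tilde A}^*\tilde P\|_2\le e(t).$$
The section $\zeta=\tilde P-\cH_{\tilde A}M$ belongs to $H_{\tilde A}$. Integrating by parts,
\begin{align*}
\|\nabla_{\tilde A}\zeta\|_2^2&=\langle\nabla_{\tilde A}\tilde P,\nabla_{\tilde A}\zeta\rangle\\
&\le e(t)\|\nabla_{\tilde A}\zeta\|_2+\int\chi_R|\Delta_AP||\zeta|+\frac CR\int_{S_R}|\nabla P||\zeta|\\
&\lesssim\big(e(t)+R^2\|\Delta_AP\|_4\big)\|\nabla_{\tilde A}\zeta\|_2 .
\end{align*}
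By \eqref{DP}, $R^2\|\Delta_AP\|_4\lesssim\tilde\eps\,t^{-5/4}$. We conclude that
\begin{equation}\label{approx}
\|\partial_t\tilde A-V(\tilde A,M)\|_2\le e(t).
\end{equation}

\smallskip\noindent{\bf Step 2: an exact solution.} By Lemma \ref{Lip}, the equation $\dot B=V(B,M(t))$ is globally well posed in $L^2$, in both directions of time. Its flow between any two times in $[t_1,T]$ has Lipschitz constant at most $L(T)=T^{o(1)}$.

Let $B_n$ be the solution with $B_n(T_n)=\tilde A(T_n)$, where $T_n=2^n$. For $t_1\le t\le T_n$, \eqref{approx} gives
$$\|B_n(t)-\tilde A(t)\|_2\le\int_t^{T_n}L(\tau)e(\tau)\,d\tau\le t^{-1/16+o(1)}.$$
Using this for $B_{n+1}$ at time $T_n$ and flowing backward, we get
$$\|B_{n+1}(t)-B_n(t)\|_2\le T_n^{-1/16+o(1)}\qquad(t_1\le t\le T_n).$$
So $B_n$ converges to a solution $B$, which satisfies the first estimate in \eqref{close}.

\smallskip\noindent{\bf Step 3: $B(t)$ is a framed instanton.} We approximate $B_n$ on $[t_1,T_n]$ by an Euler polygon $\hat B_n$ started from $\tilde A(T_n)$. One step replaces a connection $C$ by $C+v$, with $v=-\delta V(C,M)$. By elliptic regularity, it preserves the class of regular connections.

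Put $\mu=\delta|M|\le1$. Fix $K\geq 1+\sup_t\|F_{\tilde A}\|_2$ and suppose that $\|F_C\|_2\le K$. Lemma \ref{Ell} gives
$$\|v\|_4+\|\nabla v\|_2\lesssim\mu,\qquad\|\nabla v\|_4+\|v\|_8^2\lesssim\mu\|F_C\|_4 .$$
Since $\cH_CM$ is harmonic and bounded by $|M|$, the Weitzenb\"ock formula gives $|D^+v|\lesssim\mu|F_C^+|$. As $F_{C+v}=F_C+Dv+v\wedge v$, we obtain
\begin{equation}\label{step}
\begin{gathered}
\|F_{C+v}-F_C\|_2\lesssim\mu,\qquad\|F_{C+v}-F_C\|_4\lesssim\mu\|F_C\|_4,\\
\|F^+_{C+v}-F^+_C\|_2\lesssim\mu\|F_C^+\|_2+\mu^2 .
\end{gathered}
\end{equation}
The charge does not change, so the bound $\|F_C\|_2\le K$ persists as long as $\|F_C^+\|_2$ is small.

Take $n$ large, and then the step $\delta$ small depending on $n$. By induction, using \eqref{tA} and \eqref{step}, we have on $[t_1,T_n]$
\begin{gather*}
\|\hat B_n-B_n\|_2\le T_n^{-1},\qquad\|\hat B_n-\tilde A\|_4\lesssim\log T_n,\\
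\|F^+_{\hat B_n}\|_2\le T_n^{-3/16+o(1)},\qquad\|F_{\hat B_n}\|_4\le T_n^{o(1)}.
\end{gather*}
Lemma \ref{Cmp}(a) and Step 2 now give
\begin{align*}
\|F_{\hat B_{n+1}(t)}-F_{\hat B_n(t)}\|_2^2&\le T_n^{-1/16+o(1)}&&(t_1\le t\le T_n),\\
\|F_{\hat B_n(t)}-F_{\tilde A(t)}\|_2^2&\le T_n^{-1/16+o(1)}&&(T_{n-1}\le t\le T_n).
\end{align*}
Thus $F_{\hat B_n(t)}$ converges in $L^2$ to an anti-self-dual form. By Lemma \ref{Cmp}(b), $B(t)$ is a framed instanton with this curvature. Summing the last two estimates and using \eqref{tA} gives the second statement in \eqref{close}. Together with Proposition \ref{Outer}, this proves the theorem. \qed

\section{Solving for the scale and the frame: Proof of Corollary \ref{C}}\label{S7}

\noindent{\bf Proof of (1).} Here $M\in L^1$. Since $\|\dot B\|_2\lesssim|M|\|B\|_2$, the path $B(t)$ converges in $L^2$. Passing to the limit in \eqref{step} gives $\|F_{B(t')}-F_{B(t)}\|_2\lesssim\int_t^{t'}|M|$, so $F_{B(t)}$ converges too. Apply Lemma \ref{Cmp}(b) to a diagonal sequence of Euler polygons, and use \eqref{close}.

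\smallskip\noindent{\bf Proof of (2).} Let $I_a$ be the contraction of a $1$-form with $\omega_a$, so that $I_a^2=-1$ and $I_1I_2=I_3$. Put $\vartheta_0=r\,dr$ and $\vartheta_a=I_a\vartheta_0$. Then
$$V(B,M)=2\sum_aI_aD_B\cH_BM_a,\qquad B_{0,1}=-\frac{\sum_be_b\vartheta_b}{r^2(1+r^2)}.$$
Take $B=B_{0,1}$ and $h=r^2/(1+r^2)$. For a constant $X\in\operatorname{Im}\HH$,
$$\Delta_B(hX)=\Big(\Delta h-\frac{8h}{r^2(1+r^2)^2}\Big)X=0,\qquad D_B(hX)=\frac{2X\vartheta_0-\sum_b[e_b,X]\vartheta_b}{(1+r^2)^2}.$$
Thus $\cH_BX=hX$. Write $M_a=\sum_bM_{ab}e_b$. Then $(1+r^2)^2V(B,M)$ equals
$$2\sum_a[e_a,M_a]\,\vartheta_0+4\sum_c\Big(\sum_aM_{aa}\,e_c+\sum_a(M_{ca}-M_{ac})e_a\Big)\vartheta_c .$$
Let $\xi_0$ and $\xi$ be the real and imaginary parts of $2\sum M_ae_a$, that is, $\xi_0=-2\sum M_{aa}$ and $\xi=\sum[M_a,e_a]$. Comparing coefficients gives
$$V(B,M)=\xi_0\,\partial_\la B_{0,\la}\big|_{\la=1}-D_B(h\xi).$$
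The derivative of $q\mapsto B_{0,q}$ at $q=1$ in the direction $\xi_0+\xi$ is the same expression with $D_B\xi$ in place of $D_B(h\xi)$. The difference is the infinitesimal gauge transformation generated by $(1-h)\xi$, which decays like $r^{-2}$.

The vector field $V$ commutes with translations, with dilations, and with constant gauge rotations acting on both $B$ and $M$. It also commutes with gauge transformations $k$ such that $dk\in L^2$ and $k-1\in L^4$. Therefore, if $\dot{\tilde q}=2\sum M_a\tilde qe_a$, then $k(t)\cdot B_{z,\tilde q(t)}$ solves $\dot B=V(B,M)$ for a suitable path $k(t)$ of such transformations.

Now $B(t_1)$ has charge one by \eqref{close}, so $B(t_1)=k_1\cdot B_{z,\la}$ with $k_1\in H^1_{loc}$. Both connections lie in $L^2$. Hence $dk_1\in L^2$, and $k_1-c\in L^4$ for a constant $c\in SU(2)$, which we absorb into $\tilde q(t_1)$. By uniqueness in $L^2$, $B(t)$ is the solution just described. Then $q=\gamma^{-1}\tilde q$ solves \eqref{linear}. Finally, $|\log\la(t)|\lesssim1+\int_{t_1}^t|M|=o(\sqrt{\log t})$.

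\smallskip\noindent{\bf Proof of (3).} Let $\theta=(\log r)^{-\alpha}$. After the gauge transformation $x/|x|$, we have for large $r$
$$A_0=\frac\theta{2r^2}\sum e_a\vartheta_a,\qquad F_{A_0}^+=\frac{r\theta'+2\theta+\theta^2}{4r^2}\sum e_a\omega_a .$$
This gauge is balanced. Up to an integrable term, $m_a=\mu(t)e_a$ with $\mu\ge0$. Since $\int_0^t\Gamma_\tau\,d\tau=e^{-r^2/4t}/(4\pi^2r^2)$,
$$\int_{t_1}^t\mu\,d\tau=\frac14\int_2^{\sqrt t}\theta\,\frac{dr}r+C+o(1).$$
The map $q\mapsto2\sum e_aqe_a$ equals $-6$ on $\R$ and $2$ on $\operatorname{Im}\HH$.

Levinson's theorem \cite[Theorem 1.3.1]{Ea} states that $\dot q=(\Lambda+\mathcal E)q$ has a fundamental matrix $(I+o(1))\exp\int\Lambda$ if $\mathcal E\in L^1$ and $\Lambda$ is real and diagonal, with each difference of diagonal entries of constant sign. This gives the two stated laws.

To see that both occur, consider connections of the form $r^{-2}\sum f_a(r)e_a\vartheta_a$. These are exactly the connections invariant under $x\mapsto xp$ for $|p|=1$, and under $x\mapsto e_ax$ combined with conjugation by $e_a$. Such a connection is anti-self-dual if and only if
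\begin{equation}\label{asd}
rf_a'+2f_a+2f_bf_c=0\qquad\text{for }\{a,b,c\}=\{1,2,3\}.
\end{equation}
The flat ones are the five rest points of this system. They include $0$, $v_1=(-1,-1,-1)$ and $v_i=(-1,1,1)$.

For $\iota\in\{1,i\}$, take $f=v_\iota/(1+r^2)$ on $r\le\rho$, which is $B_{0,\iota}$. Take $f_a=\theta/2$ on $r\ge2\rho$, and interpolate with $\chi_\rho$. For large $\rho$, this connection has charge one and small $\|F^+\|_2$. In a smooth gauge all its derivatives are bounded. So DeTurck's trick gives a local solution with the same symmetry and finite energy. It is global by \cite[Theorem 1.1]{W2}, and it satisfies \eqref{hyp} by \cite{DW}.

Since $A(t)-A_0$ is locally bounded and lies in $L^2$, we have $f(0,t)=v_\iota$ and $f(\infty,t)=0$. The energy in $\{r\ge L(t)\}$ is small, so $f$ stays near $0$ there. The present gauge is radial, and hence it can serve as the gauge of Proposition \ref{Gauge}. Then $\gamma=1$, each $M_a$ is a multiple of $e_a$, and $\tilde A$, $\hat B_n$ and $B$ all have the above form.

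The Euler polygons keep the value $f(0)=v_\iota$. So does $B$, because their curvatures do not concentrate. The linearization of \eqref{asd} at $v_\iota$ has eigenvalues $2,-4,-4$, so its unstable manifold is a curve. It follows that $B(t)=B_{0,\la(t)\iota}$. Therefore $\dot\la/\la=-6\mu$ for $\iota=1$ and $\dot\la/\la=2\mu$ for $\iota=i$, up to integrable terms. These are the cases $\sigma=-\frac32$ and $\sigma=\frac12$. \qed

\begin{thebibliography}{99}
\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, Self-duality in four-dimensional Riemannian geometry, \emph{Proc. Roy. Soc. London Ser. A} 362 (1978), 425--461.
\bibitem{BPST} A. A. Belavin, A. M. Polyakov, A. S. Schwartz and Yu. S. Tyupkin, Pseudoparticle solutions of the Yang-Mills equations, \emph{Phys. Lett. B} 59 (1975), 85--87.
\bibitem{CDG} C. G. Callan, R. Dashen and D. J. Gross, Toward a theory of the strong interactions, \emph{Phys. Rev. D} 17 (1978), 2717--2763.
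\bibitem{DW} A. Dayaprema and A. Waldron, Convergence of the Yang-Mills flow on ALE gravitational instantons, arXiv:2605.10814.
\bibitem{Ea} M. S. P. Eastham, \emph{The asymptotic solution of linear differential systems}, Clarendon Press, Oxford, 1989.
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau-Lifshitz, and Schr\"odinger maps on $\R^2$, \emph{Comm. Math. Phys.} 300 (2010), 205--242.
\bibitem{JK} U. Jeong and T. Kim, Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$, arXiv:2609.27683.
\bibitem{KM} K. Kim and F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{Ma} A. Maciocia, Metrics on the moduli spaces of instantons over Euclidean $4$-space, \emph{Comm. Math. Phys.} 135 (1991), 467--482.
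\bibitem{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.
\bibitem{OT} S.-J. Oh and D. Tataru, The Yang-Mills heat flow and the caloric gauge, \emph{Ast\'erisque} 436 (2022).
\bibitem{Ra} J. R\aa de, Decay estimates for Yang-Mills fields: two new proofs, in \emph{Global analysis in modern mathematics}, Publish or Perish, 1993, 91--105.
\bibitem{SST} A. E. Schlatter, M. Struwe and A. S. Tahvildar-Zadeh, Global existence of the equivariant Yang-Mills heat flow in four space dimensions, \emph{Amer. J. Math.} 120 (1998), 117--128.
\bibitem{SWZ} Y. Sire, J. Wei and Y. Zheng, Infinite time bubbling for the $SU(2)$ Yang-Mills heat flow on $\R^4$, arXiv:2208.13875.
\bibitem{SWZZ} Y. Sire, J. Wei, Y. Zheng and Y. Zhou, Global oscillatory solutions for the Yang-Mills heat flow, arXiv:2601.21017.
\bibitem{St} M. Struwe, The Yang-Mills flow in four dimensions, \emph{Calc. Var. Partial Differential Equations} 2 (1994), 123--150.
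\bibitem{Tr} G. Tribe, Ruling out infinite-time bubbling under $SO(4)$-equivariant Yang-Mills flow on $\mathbb S^4\times SU(2)$, arXiv:2610.13392.
\bibitem{U1} K. K. Uhlenbeck, Connections with $L^p$ bounds on curvature, \emph{Comm. Math. Phys.} 83 (1982), 31--42.
\bibitem{U2} K. K. Uhlenbeck, Removable singularities in Yang-Mills fields, \emph{Comm. Math. Phys.} 83 (1982), 11--29.
\bibitem{W1} A. Waldron, Instantons and singularities in the Yang-Mills flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art. 113.
\bibitem{W2} A. Waldron, Long-time existence for Yang-Mills flow, \emph{Invent. Math.} 217 (2019), 1069--1147.
\end{thebibliography}
\end{document}
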